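\documentclass{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\w}{\omega}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\CP}{\mathbb CP}
\newcommand{\mJ}{\mathcal J}
\newcommand{\ov}{\overline}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Ham}{\operatorname{Ham}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qes}[thm]{Question}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Knotted symplectic surfaces and exotic circle actions]{Symplectically knotted surfaces and exotic Hamiltonian circle actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smoothly isotopic symplectic surfaces in a closed symplectic $4$-manifold need not be symplectically isotopic. We find infinitely many such tori in $(T^2\times S^2)\#6\ov{\CP^2}$, and infinitely many such links of four $(-2)$-spheres in $\CP^2\#7\ov{\CP^2}$. From the links we build a closed simply connected symplectic $6$-manifold with infinitely many Hamiltonian circle actions which are smoothly, but not symplectically, conjugate. We also show that for $n\ge3$ a closed symplectic $2n$-manifold can carry infinitely many conjugacy classes of maximal Hamiltonian tori of dimension $n-1$.
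\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper concerns the gap between smooth and symplectic isotopy for surfaces in a symplectic $4$-manifold. Two closed embedded symplectic surfaces are \textbf{symplectically isotopic} if they are joined by a smooth path of embedded symplectic surfaces. Sometimes the homology class determines the symplectic isotopy class. This holds for exceptional spheres \cite{McD90}, for surfaces of degree at most $17$ in $\CP^2$ \cite{Gro85,ST05}, and for $(-2)$-spheres in $\CP^2\#5\ov{\CP^2}$ with any symplectic form \cite{LLW}.

In general it does not. Fintushel and Stern \cite{FS99}, and then Smith \cite{Smi01} and others, found infinite families of homologous, non-isotopic symplectic surfaces. These are told apart by invariants such as the Seiberg--Witten invariants of branched covers or the fundamental groups of complements, so they are not even smoothly isotopic. For Lagrangian spheres, Seidel \cite{Sei99} used Floer homology to detect knotting that is invisible to smooth topology. As far as we know, the corresponding question for symplectic surfaces has remained open.

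\begin{qes}\label{q:main}
If two embedded symplectic surfaces in a closed symplectic $4$-manifold are smoothly isotopic, must they be symplectically isotopic?
\end{qes}

Our approach comes from the study of symplectic mapping class groups. Building on Seidel \cite{Sei08} and Evans \cite{Eva11}, Li, Li and Wu \cite{LLW} computed these groups for $\CP^2\#5\ov{\CP^2}$. To detect braids, they read a configuration of points off the exceptional curves of least area, which persist for every almost complex structure. To realize braids, they use families of complex surfaces and ball-swappings. We apply this mechanism to a pair consisting of a $4$-manifold and a surface, and answer Question \ref{q:main} in the negative.

\begin{thm}[Main Theorem 1]\label{t:main1}
In each of the following cases there are a K\"ahler structure on $X$, a smooth complex curve $S\subset X$, and a symplectomorphism $\tau$ smoothly isotopic to the identity, such that no two of the surfaces $\tau^k(S)$, $k\in\ZZ$, are symplectically isotopic.
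\begin{itemize}
\item $X=(T^2\times S^2)\#6\ov{\CP^2}$ and $S$ is a torus. More generally, for any $g\geq1$, $X$ is a suitable blow-up of a ruled surface of base genus $g$, and $S$ is connected of genus $4g-3$.
\item $X=\CP^2\#7\ov{\CP^2}$ and $S$ is a disjoint union of four $(-2)$-spheres $S_j$. Here each $\tau(S_j)$, taken by itself, is symplectically isotopic to $S_j$.
\end{itemize}
\end{thm}

The second example has consequences for group actions. In dimension four, a Hamiltonian circle action is determined by a graph which records moment values, areas and isotropy \cite{Kar99}. In dimension six, Gonz\'alez \cite{Gon11} and Kessler--Wardenski \cite{KW} studied when a semi-free action is determined by its fixed point data. We show that even the smooth action and the symplectic manifold together do not determine it.

\begin{thm}[Main Theorem 2]\label{t:main2}
There is a closed simply connected symplectic $6$-manifold $M$ with an infinite sequence of semi-free Hamiltonian circle actions such that:
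\begin{enumerate}
\item any two of the actions are conjugate by a diffeomorphism which intertwines the moment maps and acts trivially on $H^*(M;\ZZ)$;
\item no two of the corresponding subgroups are conjugate in $\Symp(M)$;
\item each of these subgroups is a maximal torus of $\Symp(M)$.
\end{enumerate}
\end{thm}

This should be compared with two finiteness theorems. Extending \cite{KKP07}, Pinsonnault \cite{Pin08} proved that a closed symplectic $4$-manifold has finitely many maximal Hamiltonian tori up to symplectomorphism. McDuff \cite{McD11}, using an idea of Borisov, proved that a closed symplectic $2n$-manifold has finitely many Hamiltonian tori of dimension $n$ up to symplectomorphism. The first theorem fails in every higher dimension, and the second fails as soon as the dimension of the torus drops by one.

\begin{thm}\label{t:tori}
For every $n\ge3$ there is a closed simply connected symplectic $2n$-manifold whose symplectomorphism group has infinitely many conjugacy classes of maximal tori of dimension $n-1$. There is also one with infinitely many conjugacy classes of maximal tori of dimension $n-2$, all conjugate to each other in the diffeomorphism group.
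\end{thm}

\subsection*{The strategy}

We describe the case of $\CP^2\#7\ov{\CP^2}$. It is a conic bundle over $\CP^1$ with six singular fibers, and $S$ consists of four disjoint sections. Their cross-ratio is a rational function $r$ of degree two on the base. The singular fibers lie over its zeros $y,y'$, its poles $w,w'$, and the two points $x,x'$ where $r=1$. The presence of $S$ therefore forces the relation
\begin{equation}\label{e:relation}
\frac{(x-y)(x-y')}{(x-w)(x-w')}=\frac{(x'-y)(x'-y')}{(x'-w)(x'-w')}.
\end{equation}
If we forget $S$, we can move the fiber over $x$ once around the fiber over $y$. The monodromy is $\tau$, and the quotient of the two sides of \eqref{e:relation} winds once around the origin.

Relation \eqref{e:relation} has no direct meaning for a non-integrable almost complex structure, but the winding number survives. The argument has three steps.
\begin{itemize}
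\item The components of the singular fibers have least area, so they persist over the contractible space of compatible almost complex structures. This trivializes a local system of relative cohomology groups, in which the cross-ratio defines an isotopy invariant $\kappa(S)$ (Section \ref{s:inv}).
\item The monodromy $\tau$ translates $\kappa(S)$ by an element of infinite order (Section \ref{s:braid}).
\item We blow up $X\times S^2$ along $S$ at one pole and along $\tau^k(S)$ at the other. In dimension six the components of a link can pass each other, so the resulting symplectic manifold does not depend on $k$. Its circle action remembers both links (Section \ref{s:six}).
\end{itemize}
Section \ref{s:tori} repeats the last step with a ball-swapping in place of $\tau$.

\begin{rmk}
Braid groups of conic bundles with any number of singular fibers appear in the later paper \cite{LLW22}, as the symplectic Torelli groups of rational surfaces of type $\mathbb D$. We do not need a computation of these groups. The additional ingredient here is the cross-ratio class, which constrains the stabilizer of a surface. We do not know whether Question \ref{q:main} has a connected counterexample in a simply connected $4$-manifold.
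\end{rmk}

\section{Conic bundles, pseudo-holomorphic fibers, and the cross-ratio class}\label{s:inv}

This section has two aims. We first describe the fibers of a conic bundle for an arbitrary compatible almost complex structure. We then use them to define the invariant $\kappa$. Throughout, $\Symp_h(X,\w)$ is the group of symplectomorphisms acting trivially on homology, and $\mJ_\w$ is the contractible space of $\w$-compatible almost complex structures.

\subsection{Basic setup}

By a \textbf{conic bundle} we mean a holomorphic map $\pi:X\to\Sigma$ from a compact complex surface onto a closed connected Riemann surface, with the following fibers. Over a finite nonempty set $Z\subset\Sigma$ they consist of two $(-1)$-curves meeting transversally at one point, and elsewhere they are smooth rational curves. Contracting one curve in each singular fiber exhibits $X$ as a blow-up of a $\CP^1$-bundle. It follows that the fiber class $F$ is primitive, and that a class in $H_2(X;\ZZ)$ orthogonal to all components of the singular fibers is an integer multiple of $F$.

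\begin{dfn}
A K\"ahler form on a conic bundle is \textbf{normalized} if its class is integral and every component of every singular fiber has area $1$.
\end{dfn}

Identify $\ov M_{0,4}$ with $\CP^1$ by the cross-ratio, so that the nodal curves correspond to $0,1,\infty$. The universal curve $\ov M_{0,5}\to\ov M_{0,4}$ is a conic bundle with four disjoint sections of square $-1$. Let $r:\Sigma\to\CP^1$ be a nonconstant holomorphic map which is unramified over $0,1,\infty$, and put
\[
X_r=\Sigma\times_{\CP^1}\ov M_{0,5}.
\]
This is a conic bundle with $Z=r^{-1}\{0,1,\infty\}$. It has four disjoint sections $S_1,\dots,S_4$ of square $-\deg r$. In particular their homology classes are distinct. We write $S$ for their union.

For the rest of this section $X=X_r$, and $\w$ is a normalized K\"ahler form on it.

\subsection{The fibers of an almost complex structure}

We use Gromov compactness, positivity of intersections and the adjunction formula \cite{MS12}, together with the following standard facts about a closed symplectic $4$-manifold with a compatible $J$ \cite{McD90,HLS97,Wen18}.
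\begin{itemize}
\item The class of an embedded symplectic sphere of square $-1$ is represented by a $J$-holomorphic stable map of genus zero.
\item The class of an embedded symplectic sphere of square $0$ is represented by such a stable map through any given point.
\item An embedded $J$-holomorphic sphere of square at least $-1$ is Fredholm regular.
\end{itemize}

\begin{lma}\label{l:fibers}
Let $J\in\mJ_\w$.
\begin{enumerate}
\item For $z\in Z$, the class of each component of $\pi^{-1}(z)$ contains exactly one $J$-holomorphic sphere. It is embedded and depends smoothly on $J$. The two spheres belonging to $z$ meet once, transversally. Their unions $C_z(J)$, $z\in Z$, are pairwise disjoint.
\item Call a \textbf{$J$-fiber} either an embedded $J$-holomorphic sphere of class $F$ or one of the curves $C_z(J)$. The nonconstant part of any $J$-holomorphic stable map of genus zero and class $F$ parametrizes a $J$-fiber. Every point of $X$ lies on exactly one $J$-fiber.
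\end{enumerate}
\end{lma}

\begin{proof}
Every nonconstant $J$-holomorphic sphere has positive integer area. A stable map of area $1$ therefore has a single nonconstant component, which is simple. In the classes of (1), it is embedded by adjunction and unique by positivity of intersections. It is regular, so it varies smoothly with $J$. The intersection pattern follows from positivity of intersections.

Now consider a stable map of class $F$, which has area $2$. If it has one nonconstant component, this is simple because $F$ is primitive, and it is embedded by adjunction. Otherwise it has two nonconstant components of area $1$, in classes $E$ and $F-E$.

The class $F$ is represented by $C_z(J)$ and pairs trivially with both components of that curve. So it pairs nonnegatively with every irreducible $J$-holomorphic curve. Since $F^2=0$, we get $E\cdot F=0$. Suppose the sphere of class $E$ is not one of those in (1). Then it pairs nonnegatively, hence trivially, with both components of every $C_z(J)$. So $E$ is a multiple of $F$ and has even area, a contradiction. Thus the two spheres form some $C_z(J)$.

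Every point lies on the image of a stable map of class $F$. Distinct $J$-fibers have no common component and have intersection number zero, so they are disjoint.
\end{proof}

\subsection{A trivial local system}

For $J\in\mJ_\w$ put
\[
A(J)=\bigcup_{r(z)\in\{0,\infty\}}C_z(J),\qquad
B(J)=\bigcup_{r(z)=1}C_z(J),\qquad
V_J=H^1\big(X\setminus A(J),\,B(J);\ZZ\big).
\]
Let $J_t$ be a smooth path in $\mJ_\w$. By Lemma \ref{l:fibers}(1), the curves $C_z(J_t)$ move by an isotopy of embedded surfaces with transverse double points. Hence there is an ambient isotopy $\Theta_t$ with
\begin{equation}\label{e:theta}
\Theta_0=\mathrm{id},\qquad \Theta_t(C_z(J_0))=C_z(J_t)\quad\text{for all }z\in Z.
\end{equation}
It identifies $V_{J_t}$ with $V_{J_0}$. The same applies to families with more parameters, so the pairs $(X\setminus A(J),B(J))$ form a locally trivial bundle over any smooth family in $\mJ_\w$. Thus the groups $V_J$ form a local system. Since $\mJ_\w$ is contractible, they are all canonically identified with one group $V$.

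If $f\in\Symp_h(X,\w)$, then $C_z(f_*J)=f(C_z(J))$. The maps $(f^{-1})^*:V_J\to V_{f_*J}$ commute with parallel transport, so they define an action of $\Symp_h(X,\w)$ on $V$.

\begin{lma}\label{l:unipotent}
Suppose $X$ is simply connected. For $f,f'\in\Symp_h(X,\w)$ and $v\in V$, the element $f'v-v$ is fixed by $f$.
\end{lma}

\begin{proof}
Consider the exact sequence $H^0(B)\to V\to H^1(X\setminus A)$. Parallel transport and elements of $\Symp_h$ respect the labels and the orientations of the spheres in $A$ and $B$. So $\Symp_h$ acts trivially on $H^0(B)$. It also acts trivially on $H^1(X\setminus A)$, because $H_1(X\setminus A)$ is generated by the meridians of the spheres in $A$. Therefore $f'v-v$ comes from $H^0(B)$, and is fixed.
\end{proof}

\subsection{The cross-ratio class}

\begin{dfn}
A \textbf{link} is a union $S'$ of four disjoint, connected, closed, embedded symplectic surfaces $S_1',\dots,S_4'\subset X$ with $[S'_j]=[S_j]$.
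\end{dfn}

The components are labeled by their homology classes, so every isotopy of links respects the labels.

Given a link $S'$, choose $J\in\mJ_\w$ for which it is holomorphic. Since $S'_j\cdot F=1$, the surface $S_j'$ meets each $J$-fiber at exactly one point, which is a smooth point of the fiber. The four points obtained in this way are distinct. On $C_z(J)$ they are distributed among the two components as they are on $\pi^{-1}(z)$, because this distribution is determined by intersection numbers. Each $J$-fiber is thus a stable curve with four marked points. Sending a point to the modulus of the $J$-fiber through it defines a map $\Lambda_{J,S'}:X\to\ov M_{0,4}=\CP^1$. It takes the value $r(z)$ on $C_z(J)$ and avoids $0,1,\infty$ elsewhere. So it restricts to a map of pairs
\begin{equation}\label{e:lambda}
\Lambda_{J,S'}:\big(X\setminus A(J),\,B(J)\big)\longrightarrow(\CC^*,1).
\end{equation}
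For the given complex structure of $X$ and the link $S$, this map is $r\circ\pi$.

\begin{lma}\label{l:continuous}
Let $S'_t$ be a smooth path of links and $J_t$ a smooth path in $\mJ_\w$ such that $S_t'$ is $J_t$-holomorphic. Then $\Lambda_{J_t,S'_t}(p)$ is continuous in $(t,p)$.
\end{lma}

\begin{proof}
Let $(t_i,p_i)\to(t,p)$, and view the $J_{t_i}$-fiber through $p_i$ as a stable map with four marked points. Any subsequence has a further subsequence which Gromov converges. The image of the limit contains $p$, so by Lemma \ref{l:fibers}(2) its nonconstant part parametrizes the $J_t$-fiber through $p$. Its $j$th marked point maps to the $j$th component of $S'_t$.

The marked points therefore have distinct images, all of them smooth points of the fiber. A maximal tree of constant components would then carry at most two special points in total, counting marked points and points of attachment to nonconstant components. Stability rules this out. So the limit is exactly the marked $J_t$-fiber through $p$. The lemma follows because the forgetful map to $\ov M_{0,4}$ is continuous in the Gromov topology.
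\end{proof}

\begin{prp}\label{p:kappa}
Let $\kappa(S')\in V$ be the pull-back under \eqref{e:lambda} of the positive generator of $H^1(\CC^*,1;\ZZ)$. Then $\kappa(S')$ depends only on the symplectic isotopy class of $S'$. Moreover $\kappa(fS')=f\kappa(S')$ for all $f\in\Symp_h(X,\w)$.
\end{prp}

\begin{proof}
The compatible almost complex structures making a given symplectic submanifold holomorphic form a nonempty contractible space. So along an isotopy of links $S'_t$, possibly constant, we can choose a path $J_t$ as in Lemma \ref{l:continuous} with prescribed endpoints. With $\Theta_t$ as in \eqref{e:theta}, the maps $\Lambda_{J_t,S'_t}\circ\Theta_t$ form a homotopy of maps $(X\setminus A(J_0),B(J_0))\to(\CC^*,1)$. This proves the first statement. The second follows from $\Lambda_{f_*J,fS'}=\Lambda_{J,S'}\circ f^{-1}$.
\end{proof}

\section{Braiding of singular fibers and knotted surfaces}\label{s:braid}

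In this section we construct the examples of Theorem \ref{t:main1} and compute their cross-ratio classes. The connected examples are quotients of links by a free action, so the two cases can be treated together.

\subsection{The surfaces}

Let $\bar\Sigma$ be a closed Riemann surface of genus $g\ge0$. Choose a holomorphic map $\bar r:\bar\Sigma\to\CP^1$ of degree $d\ge2$ which is unramified over $0,1,\infty$. We take $d=2$ when $g\le1$.

If $g=0$, let $\Gamma$ be the trivial group and $\Sigma=\bar\Sigma$. If $g\ge1$, let $\Gamma\cong(\ZZ/2)^2$ be the group generated by the double transpositions of four letters, and let $\Sigma\to\bar\Sigma$ be a connected unramified Galois cover with group $\Gamma$. Let $r$ be the pull-back of $\bar r$ to $\Sigma$, and let $X=X_r$.

The group $\Gamma$ acts on $\ov M_{0,5}$ by permuting the first four marked points. Double transpositions preserve the cross-ratio, so this action covers the identity of $\ov M_{0,4}$. Hence $\Gamma$ acts diagonally, and freely, on $X$. The quotient $\bar X=X/\Gamma$ is a conic bundle over $\bar\Sigma$ with $3d$ singular fibers, and $X=\bar X\times_{\bar\Sigma}\Sigma$. In particular $\bar X$ is diffeomorphic to $(\bar\Sigma\times S^2)\#3d\,\ov{\CP^2}$. Put $\bar S=S/\Gamma$.
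\begin{itemize}
\item If $g=0$, then $\bar X=X$ is $\CP^2\#7\ov{\CP^2}$, and $\bar S=S$ consists of four $(-2)$-spheres.
\item If $g\ge1$, then $\Gamma$ permutes the four sections simply transitively. So $\bar S\cong\Sigma$ is connected, of genus $4g-3$.
\end{itemize}

\subsection{The monodromy}

Choose distinct points $x,x'\in\bar r^{-1}(1)$ and a point $y\in\bar r^{-1}(0)$. Let $\Delta\subset\bar\Sigma$ be an open disk which meets $\bar r^{-1}\{0,1,\infty\}$ exactly in $\{x,y\}$. Let $\ell:\RR/\ZZ\to\Delta\setminus\{y\}$ be a smooth loop based at $x$ which goes once around $y$ in the positive direction. Then
\begin{equation}\label{e:wind}
\bar r\circ\ell\ \text{ is a loop in $\CC^*$ of winding number }1.
\end{equation}

Contract one component of each singular fiber of $\bar X$. This gives a $\CP^1$-bundle $P\to\bar\Sigma$, with a point $p_z$ over each critical value $z$. Let $P'=P\setminus\{p_z:z\neq x\}$. For $p\in P'$, let $\bar X_p$ be the blow-up of $P$ at $p$ and at the points $p_z$, $z\ne x$. These surfaces form a smooth holomorphic family over $P'$, and $\bar X_{p_x}=\bar X$.

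Let $L\subset P'$ be the compact set of points lying over the image of $\ell$. For $p\in L$ the surface $\bar X_p$ is a conic bundle. Its anticanonical bundle is positive on every component of every fiber, so $-K_{\bar X_p}+bF$ is ample for large integers $b$. Ampleness is open in families and persists when $b$ increases. So one integer $b$ works for all $p$ in a neighborhood $U$ of $L$. Using projective embeddings locally on $U$ and a partition of unity, choose a smooth family of K\"ahler forms $\bar\w_p$, $p\in U$, in these classes. The form $\bar\w=\bar\w_{p_x}$ is normalized, and so is its pull-back $\w$ to $X$. By Moser's theorem, the family $(\bar X_p,\bar\w_p)$ is a locally trivial symplectic fibration over $U$.

Lift $\ell$ to a smooth loop $p(t)$ in $L$ based at $p_x$. Write $\bar X_t=\bar X_{p(t)}$, and let $\pi_t:X_t\to\Sigma$ be its pull-back to $\Sigma$. A symplectic connection over the circle gives symplectomorphisms $\bar\Phi_t:\bar X\to\bar X_t$ for $t\in\RR$. They lift to symplectomorphisms $\Phi_t:X\to X_t$ with
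\[
\Phi_0=\mathrm{id},\qquad \Phi_{t+1}=\Phi_t\circ\Phi_1 .
\]
We define $\bar\tau=\bar\Phi_1^{-1}$ and $\tau=\Phi_1^{-1}$.

\begin{lma}\label{l:tau}
Both $\bar\tau$ and $\tau$ are smoothly isotopic to the identity. If $g=0$, then $\tau(S_j)$ is symplectically isotopic to $S_j$ for each $j$.
\end{lma}

\begin{proof}
The loop $p(t)$ lies in $P|_\Delta\setminus\{p_y\}$, which is a simply connected subset of $P'$. The surfaces $\bar X_p$ and their pull-backs to $\Sigma$ form smooth fiber bundles over all of $P'$. This proves the first statement.

Let $g=0$. The curve $S_j$ is the proper transform of a section $\sigma_j$ of $P$. Choose a second closed lift of $\ell$ based at $p_x$, lying in $\sigma_j$ if $p_x\in\sigma_j$, and avoiding $\sigma_j$ otherwise. Let $\tau'$ be the symplectomorphism that it defines. Along this lift the proper transforms of $\sigma_j$ form a smooth loop of complex curves. Pulling them back to $X$ gives a symplectic isotopy from $S_j$ to $\tau'(S_j)$. Any two lifts of $\ell$ are homotopic in $L$, because $\CP^1$ is simply connected. So $\tau'$ is symplectically isotopic to $\tau$.
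\end{proof}

In particular $\tau\in\Symp_h(X,\w)$, and each $\tau^k(S)$ is a link. Choose points $\tilde x,\tilde x'\in\Sigma$ over $x,x'$. Let $\gamma$ be a path in $X$ from $\pi^{-1}(\tilde x')$ to $\pi^{-1}(\tilde x)$ which avoids the fibers over $r^{-1}\{0,\infty\}$. It is a relative cycle, so it pairs with $V$.

\begin{prp}\label{p:shift}
For all $k\in\ZZ$ we have $\langle\kappa(\tau^kS),\gamma\rangle=\langle\kappa(S),\gamma\rangle+k$.
\end{prp}

\begin{proof}
Let $J_t\in\mJ_\w$ be the pull-back of the complex structure of $X_t$ by $\Phi_t$, and take $\Theta_t$ as in \eqref{e:theta}. The curves $\Phi_t(C_z(J_t))$ are the singular fibers of $\pi_t$. The critical values of $\pi_t$ which start over $x$ move along lifts of $\ell$, and all the others stay fixed. Therefore
\[
\gamma_t=r\circ\pi_t\circ\Phi_t\circ\Theta_t\circ\gamma
\]
is a continuous family of paths in $\CC^*$, and $\gamma_t$ runs from $1$ to $\bar r(\ell(t))$. By \eqref{e:wind}, the winding number of the loop $\gamma_k$ equals that of $\gamma_0$ plus $k$.

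On the other hand, $\tau^k(S)=\Phi_k^{-1}(S)$ is $J_k$-holomorphic, and its cross-ratio map is $r\circ\pi\circ\Phi_k$. So the winding number of $\gamma_k$ is $\langle\kappa(\tau^kS),\gamma\rangle$.
\end{proof}

\subsection{Conclusion of Main Theorem 1}

\begin{proof}[Proof of Theorem \ref{t:main1}]
The examples are $(\bar X,\bar\w,\bar S,\bar\tau)$. A symplectic isotopy from $\bar\tau^k(\bar S)$ to $\bar\tau^l(\bar S)$ has as its preimage in $X$ an isotopy of links from $\tau^k(S)$ to $\tau^l(S)$. Propositions \ref{p:kappa} and \ref{p:shift} then give $k=l$. The remaining assertions are Lemma \ref{l:tau}.
\end{proof}

The next section needs a version of this for pairs of links.

\begin{cor}\label{c:pairs}
Let $g=0$ and $f\in\Symp_h(X,\w)$. If $f(S)$ is symplectically isotopic to $S$, and $f(\tau^kS)$ is symplectically isotopic to $\tau^lS$, then $k=l$.
\end{cor}

\begin{proof}
By Proposition \ref{p:kappa} and Lemma \ref{l:unipotent},
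\[
\kappa(\tau^lS)-\kappa(S)=f\big(\tau^k\kappa(S)-\kappa(S)\big)=\kappa(\tau^kS)-\kappa(S).
\]
Now pair with $\gamma$ and apply Proposition \ref{p:shift}.
\end{proof}

\section{Hamiltonian circle actions in dimension six}\label{s:six}

We now prove Theorem \ref{t:main2}. The construction is given in a form that can be used again in Section \ref{s:tori}.

\subsection{The manifolds \texorpdfstring{$M_k$}{Mk}}\label{s:Mk}

In this subsection $(X,\w)$ is any closed simply connected symplectic $4$-manifold, $S$ is a union of disjoint embedded symplectic spheres $S_j$, and $\tau$ is a symplectomorphism such that
\begin{equation}\label{e:hyp}
\tau(S_j)\ \text{ is symplectically isotopic to $S_j$ for each $j$.}
\end{equation}
By the symplectic neighborhood theorem, a neighborhood $\mathcal N$ of $S$ carries a circle action rotating the normal disks, with a proper moment map $\nu:\mathcal N\to[0,\eta)$ and $\nu^{-1}(0)=S$. Give $S^2$ area $1$, and let $h:S^2\to[0,1]$ be the moment map of the rotation. Denote by $q_+$ the pole where $h=1$.

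Fix $0<\epsilon<\min(\eta,\frac13)$. For $k\in\ZZ$, the functions
\begin{equation}\label{e:cuts}
\nu+h\qquad\text{and}\qquad \nu\circ\tau^{-k}+1-h
\end{equation}
generate circle actions on open subsets of $X\times S^2$, which are free on their $\epsilon$-levels. Remove the two sets where these functions are less than $\epsilon$, and collapse the orbits in the boundary. This symplectic cut \cite{Ler95} is a closed symplectic manifold $M_k$. It is the blow-up of $X\times S^2$ along $S$ at one pole and along $\tau^k(S)$ at the other, so it is simply connected. The rotation of $S^2$ descends to a semi-free Hamiltonian circle action on $M_k$, whose moment map $\mu:M_k\to[0,1]$ is induced by $h$.

The point of the next proposition is that $\epsilon$ does not depend on $k$.

\begin{prp}\label{p:same}
For all sufficiently small $\epsilon$, there are symplectomorphisms $\Psi_k:M_0\to M_k$ for every $k\in\ZZ$.
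\end{prp}

\begin{proof}
By \eqref{e:hyp} and Lemma \ref{l:straighten}, there are Hamiltonians $H_{j,t}$ on $X$ whose time-one maps $g_j$ agree with $\tau$ near $S_j$. Let $D=\{h>\frac12\}\subset S^2$, and choose distinct points $q_j\in D$. Choose also:
\begin{itemize}
\item functions $K_j$ with compact support in $D$, whose time-one maps $a_j$ send $q_+$ to $q_j$;
\item functions $\chi_j$ on $X$ with disjoint supports, with $\chi_j=1$ near $S_j$;
\item functions $\zeta_j$ with disjoint compact supports in $D$, with $\zeta_j=1$ near $q_j$.
\end{itemize}
Let $a$ and $b$ be the time-one maps of the Hamiltonians $\sum_j\chi_jK_j$ and $\sum_j H_{j,t}\zeta_j$ on $X\times S^2$. Both are supported in $X\times D$. We have $a=\mathrm{id}\times a_j$ near $S_j\times S^2$, and $b=g_j\times\mathrm{id}$ near $X\times\{q_j\}$. Put
\[
\hat\tau=\tau\times\mathrm{id},\qquad \psi=a^{-1}\circ b^{-1}\circ\hat\tau\circ a .
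\]
Then $\psi=\hat\tau$ on $\{h\le\frac12\}$, and $\psi$ is the identity on an open neighborhood $\mathcal U$ of $S\times\{q_+\}$.

Take $\epsilon$ so small that $\{\nu+1-h\le\epsilon\}\subset\mathcal U$. For every $k$, the symplectomorphism $\hat\tau^k\circ\psi^{-k}$ is the identity on $\{h\le\frac12\}$ and equals $\hat\tau^k$ on $\mathcal U$. Near the regions being removed, it therefore carries the functions \eqref{e:cuts} for $M_0$ to those for $M_k$. So it descends to the required map $\Psi_k$.
\end{proof}

\subsection{Recovering the links from the action}

For the rest of this section $(X,\w,S,\tau)$ is the example of Section \ref{s:braid} with $g=0$. It satisfies \eqref{e:hyp} by Lemma \ref{l:tau}. We fix $\epsilon$ as in Proposition \ref{p:same}.

The cuts do not affect the region $\epsilon<h<1-\epsilon$. So for $\epsilon<t<1-\epsilon$ the reduced space $\mu^{-1}(t)/S^1$ is canonically $(X,\w)$. The fixed set at level $\epsilon$ is the image $Q$ of $S\times\{h=\epsilon\}$. Its normal bundle splits into weight bundles $N_+\oplus N_-$. The line bundle $N_-$ is tangent to the exceptional divisor, along which $\mu$ decreases away from $Q$. The line bundle $N_+$ is tangent to the image $Y_0$ of $S\times\{\epsilon\le h<\frac12\}$, along which $\mu$ increases.

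\begin{dfn}
An \textbf{ascending germ} is a germ along $Q$ of an invariant $4$-dimensional submanifold $Y\supset Q$ with $TY|_Q=TQ\oplus N_+$. For a small representative $Y$ and $t>\epsilon$ close to $\epsilon$, its \textbf{trace} at level $t$ is the image of $Y\cap\mu^{-1}(t)$ in $X$.
\end{dfn}

\begin{lma}\label{l:trace}
For $t$ close enough to $\epsilon$, the trace of an ascending germ is a link symplectically isotopic to $S$.
\end{lma}

\begin{proof}
The trace of $Y_0$ is $S$. Let $Y_1$ be another ascending germ. Identify a neighborhood of $Q$ with a neighborhood of the zero section of $N_+\oplus N_-$ by an equivariant exponential map. Near $Q$, each $Y_i$ is the graph of an equivariant fiber-preserving map $u_i:N_+\to N_-$, which vanishes along $Q$ together with its derivative. For $s\in[0,1]$, let $Y_s$ be the graph of $(1-s)u_0+su_1$ over a small invariant closed disk bundle.

All the $Y_s$ have the same tangent spaces along $Q$. If the disk bundle is small enough, they are therefore symplectic, and $\mu|_{Y_s}$ has a nondegenerate minimum along $Q$, with $\mu>\epsilon$ and no critical points elsewhere. For $t$ close to $\epsilon$, the sets $Y_s\cap\mu^{-1}(t)$ are then regular levels which avoid $\partial Y_s$ for all $s$. Their quotients by the circle are the symplectic reductions of the $Y_s$. They form a smooth path of embedded symplectic surfaces in $(X,\w)$.
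\end{proof}

The same argument at level $1-\epsilon$ recovers the isotopy class of $\tau^k(S)$.

Suppose a symplectomorphism $G:M_k\to M_l$ conjugates one circle subgroup to the other. It either preserves or inverts the action, so $\mu\circ G$ equals $\mu$ or $1-\mu$. In both cases $G$ induces a symplectomorphism $f$ of the reduced space $(X,\w)$ at level $\frac12$. Define the \textbf{type} of $G$ to be the pair consisting of the sign, $+$ in the first case and $-$ in the second, and the action of $f$ on $H_2(X;\ZZ)$. Types multiply under composition. They lie in a finite group, because $f_*$ is an isometry of a lattice of signature $(1,7)$ which fixes a class of positive square.

\begin{prp}\label{p:type}
If there is a map $G:M_k\to M_l$ of trivial type, then $k=l$.
\end{prp}

\begin{proof}
Such a map is equivariant and preserves $\mu$. It induces a smooth path $f_t\in\Symp_h(X,\w)$, $\epsilon<t<1-\epsilon$, with $f_{1/2}=f$. It carries $Q$ and $N_+$ for $M_k$ to the corresponding objects for $M_l$. So $G(Y_0)$ is an ascending germ, and its trace at level $t$ is $f_t(S)$. By Lemma \ref{l:trace}, $f_t(S)$ is symplectically isotopic to $S$ for $t$ near $\epsilon$, and hence for all $t$. In the same way, starting from level $1-\epsilon$, the link $f_t(\tau^kS)$ is symplectically isotopic to $\tau^lS$ for all $t$. Corollary \ref{c:pairs}, applied to $f$, gives $k=l$.
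\end{proof}

\subsection{Maximality, and conclusion of Main Theorem 2}

\begin{lma}\label{l:maximal}
The circle is a maximal torus of $\Symp(M_k)$.
\end{lma}

\begin{proof}
Let $T\subset\Symp(M_k)$ be a torus containing it. Then $T$ preserves $\mu$, $Q$ and $N_+$. Exponentiating $N_+$ for a $T$-invariant metric gives a $T$-invariant ascending germ. So for every $t>\epsilon$ close to $\epsilon$, the torus $T$ acts on the reduced space $(X,\w)$ and preserves a link $S'$.

Choose a $T$-invariant $J\in\mJ_\w$ for which $S'$ is holomorphic. Since $T$ is connected, it preserves each $S'_j$ and each of the six curves $C_z(J)$. It thus acts holomorphically on the sphere $S'_j$ with six fixed points, hence trivially. It follows that $T$ preserves every smooth $J$-fiber and fixes four points on it. So $T$ acts trivially on $X$.

This shows that the $T$-orbits are circles on a nonempty open subset of $M_k$. An effective torus action on a connected manifold is free on a dense set, so $\dim T=1$.
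\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main2}]
Let $M=M_0$, and transport the action on $M_k$ to $M$ by $\Psi_k$. Call the resulting subgroup $T_k$. Statement (3) is Lemma \ref{l:maximal}.

If $G:M_k\to M_l$ and $G':M_k\to M_{l'}$ have the same type, then $G'\circ G^{-1}$ has trivial type, so $l=l'$ by Proposition \ref{p:type}. There are finitely many types. Hence each $T_k$ is conjugate in $\Symp(M)$ to $T_l$ for only finitely many $l$, and an infinite subsequence satisfies (2).

For (1), use Lemma \ref{l:tau} to choose a smooth path $\rho_s$ of diffeomorphisms of $X$, equal to the identity for $s\le\frac13$ and to $\tau^k$ for $s\ge\frac23$. The map $(p,q)\mapsto(\rho_{h(q)}(p),q)$ descends to an equivariant diffeomorphism $D_k:M_0\to M_k$ which preserves $\mu$. So $\Psi_k^{-1}\circ D_k$ conjugates the action with index $0$ to the action with index $k$, and intertwines their moment maps.

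By construction, $\Psi_k^{-1}\circ D_k$ is induced by a diffeomorphism of $X\times S^2$ which is isotopic to the identity and equals the identity near the regions being removed. It therefore fixes the classes of the exceptional divisors and the classes coming from $X\times S^2$. These generate $H^2(M;\ZZ)$. The cohomology of $M$ is torsion-free and vanishes in odd degrees, so Poincar\'e duality finishes the proof.
\end{proof}

\section{On tori of higher dimension}\label{s:tori}

In this section we prove Theorem \ref{t:tori}. The main step is the following.

\begin{prp}\label{p:rank2}
There is a closed simply connected symplectic $6$-manifold with infinitely many pairwise non-conjugate maximal tori of dimension two, each with moment polytope $[0,2]\times[0,1]$.
\end{prp}

We apply Section \ref{s:Mk} to an equivariant version of the ball-swappings of \cite{Wu14,LLW}. The resulting actions are distinguished by a closed braid, which is an instance of the painting invariant of Karshon and Tolman \cite{KT03}. Proposition \ref{p:same} places them on a single symplectic manifold.

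\subsection{An equivariant ball-swapping}

Give $S^2\times S^2$ the form $\sigma+du\wedge d\theta$, where $(u,\theta)\in[0,2]\times\RR/\ZZ$ are action-angle coordinates on the second factor. Choose four disjoint Darboux disks $\Delta_j$ in the first factor, with centers $z_j$ and radial area coordinates $\nu_j$. Fix $0<c<\frac12$ smaller than their areas. Let $X$ be the blow-up of $S^2\times S^2$ at eight points obtained by cutting along $\nu_j+u=c$ and $\nu_j+2-u=c$. It has a circle action with moment map $u$. Let $S_j\subset X$ be the invariant symplectic sphere coming from $\{z_j\}\times S^2$.

Let $\delta$ be an area-preserving Dehn twist of $(S^2,\sigma)$, supported away from the disks, about a curve separating $\Delta_1\cup\Delta_2$ from $\Delta_3\cup\Delta_4$. Choose a Hamiltonian isotopy $\varphi_u$ of $S^2$ with $\varphi_u=\mathrm{id}$ for $u\le\frac12$ and $\varphi_u=\delta$ for $u\ge\frac32$. Its vector field $\xi_u$ satisfies $\iota_{\xi_u}\sigma=dH_u$, where we take $H_u=0$ for $u\notin[\frac12,\frac32]$. Define
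\[
\tau(z,u,\theta)=\big(\varphi_u(z),\,u,\,\theta-H_u(\varphi_u(z))\big).
\]
We have $\tau^*\sigma=\sigma+du\wedge d(H_u\circ\varphi_u)$, so $\tau$ is symplectic. It is equivariant, and it is the identity near the eight balls. Hence it descends to $X$.

For any smooth loop $z(u)$ in $S^2$ which equals $z_j$ outside $[\frac12,\frac32]$, the points $(z(u),u,\theta)$ sweep out an embedded symplectic sphere in $X$. The sphere $\tau(S_j)$ is of this form, with $z(u)=\varphi_u(z_j)$. Since $S^2$ is simply connected, \eqref{e:hyp} holds.

\subsection{Conclusion of Theorem \ref{t:tori}}

\begin{proof}[Proof of Proposition \ref{p:rank2}]
Carry out the construction of Section \ref{s:Mk} with $\mathcal N$ and $\nu$ invariant under the circle action on $X$, and with $\mathcal N$ disjoint from the levels $u=0,2$. The manifolds $M_k$ are all symplectomorphic by Proposition \ref{p:same}. Each has a Hamiltonian $T^2$-action with moment map $(u,h)$ and image $[0,2]\times[0,1]$.

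Consider the rectangle $R=[c,2-c]\times[\epsilon,1-\epsilon]$. Over $R$ the cuts remove nothing, and they only collapse circles contained in $T^2$-orbits. So the orbit space over $R$ is $S^2\times R$. The non-free orbits form four disjoint sections over $\partial R$. These sections are constant and equal to $z_j$ on three sides. On the side $h=1-\epsilon$ they are $u\mapsto\varphi_u^k(z_j)$. We obtain a bundle of four-pointed spheres over $\partial R$ with monodromy $\delta^{\pm k}$, the sign depending on conventions.

A symplectomorphism $M_k\to M_l$ which conjugates the tori induces an integral affine symmetry of $[0,2]\times[0,1]$. The sides have different lengths, so this symmetry is a product of reflections in the two axes of the rectangle, and it preserves $R$. Hence the two bundles over $\partial R$ are homeomorphic, and $\delta^k$ is conjugate to $\delta^{\pm l}$ in the extended mapping class group of the four-pointed sphere. A conjugate of $\delta^k$ is the $\pm k$th power of a twist about an essential curve, and a power of such a twist determines its exponent \cite[Chapter 3]{FM12}. Thus $|k|=|l|$.

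Finally, suppose the action extends to a larger torus. The extension is Hamiltonian because $M_k$ is simply connected, so it is a toric action of $T^3$. Exactly four $T^2$-fixed points lie over the corner $(c,\epsilon)$ of $R$, so they are fixed by $T^3$. They correspond to four distinct vertices of the moment polytope of $T^3$ which have the same projection to $\RR^2$. But a convex polytope has no three collinear vertices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tori}]
Let $M$ and the pairwise non-conjugate maximal tori $T_k$ be those of Proposition \ref{p:rank2} or of Theorem \ref{t:main2}. Their common moment polytope $\Pi$ is a box with sides of length at most $2$. Put $m=n-3$, and consider the tori $T_k'=T_k\times(S^1)^m$ acting on $M\times(S^2)^m$, where each sphere has area $3$. In the case of Theorem \ref{t:main2}, they are all smoothly conjugate.

A symplectic conjugacy from $T'_k$ to $T'_l$ induces an integral affine symmetry of $\Pi\times[0,3]^m$. The faces $\Pi\times\{\text{vertex}\}$ are the maximal faces with no edge of length $3$, so they are permuted. Their preimages are copies of $M$, on which the two tori act through $T_k$ and $T_l$. Hence $T_k$ is conjugate to $T_l$, and $k=l$.

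Let $T$ be a torus of symplectomorphisms containing $T_k'$. It preserves $M\times\{\mathrm{pt}\}$ for any fixed point $\mathrm{pt}$ of $(S^1)^m$, and acts on it through $T_k$ by maximality. The kernel of this restricted action acts faithfully on a normal space $\CC^m$, so it has dimension at most $m$. Therefore $T=T'_k$.
\end{proof}

\appendix

\section{Straightening a symplectomorphism near a sphere}

The following lemma is standard; compare \cite[Section 4]{Eva11}. We include the argument.

\begin{lma}\label{l:straighten}
Let $C$ be an embedded symplectic sphere in a closed symplectic $4$-manifold $(X,\w)$. Let $\tau$ be a symplectomorphism such that $\tau(C)$ is symplectically isotopic to $C$. Then some $g\in\Ham(X,\w)$ agrees with $\tau$ on a neighborhood of $C$.
\end{lma}

\begin{proof}
By Moser's theorem and the connectedness of $\Symp(S^2)$, we can parametrize the isotopy by embeddings $i_t:C\to X$ such that $i_0$ is the inclusion, $i_1=\tau|_C$, and $i_t^*\w$ is constant. The covector field $\w(\partial_ti_t,\cdot)$ along $i_t(C)$ pulls back to a closed, hence exact, form on $C$. So it is the differential along $i_t(C)$ of a function on $X$, which can be chosen smoothly in $t$. The corresponding Hamiltonian flow extends $i_t$. After composing $\tau$ with the inverse of its time-one map, we may assume that $\tau$ fixes $C$ pointwise.

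The derivative of $\tau$ is now a symplectic automorphism of the normal bundle of $C$. The group of these automorphisms retracts to $\operatorname{Map}(S^2,U(1))$, which is connected. Any path in it starting at the identity is induced by Hamiltonians which near $C$ are quadratic in the normal directions. So we may also assume that $d\tau$ is the identity along $C$.

In a Weinstein neighborhood of the diagonal, the graph of $\tau$ near $C$ is then the graph of a closed $1$-form $\alpha$, which vanishes along $C$ together with its derivative. The forms $t\alpha$, $t\in[0,1]$, define a path of symplectic embeddings of a smaller neighborhood of $C$. This path runs from the inclusion to $\tau$ and fixes $C$ pointwise. Since $H^1(C;\RR)=0$, it is generated by Hamiltonians defined near $C$. Cutting them off gives $g$.
\end{proof}

\end{document}
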